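\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{leme}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\MF}{\operatorname{MF}}

\begin{document}
\begin{center}
{\Large Lines on a cubic hypersurface and the symmetric square\\[1mm]
of its Kuznetsov component}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
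\end{center}

\bigskip

\section*{Introduction}

In 2014 (\cite{GSh}), Sergey Galkin and Evgeny Shinder found a relation, in the
Grothendieck ring of varieties, between a smooth cubic hypersurface
$Y\subset\mathbb P^{n+1}$, its Hilbert square and its Fano variety of lines $F$.
Belmans, Fu and Raedschelders (\cite{BFR}) lifted it to a semiorthogonal
decomposition of the derived category of the Hilbert square. Let
$\cA=\langle\cO_Y,\dots,\cO_Y(n-2)\rangle^\perp$ be the Kuznetsov component of
$Y$. Comparing their decomposition with that of \cite{KPS}, one gets
\begin{equation}\label{class}
[D^b(F)]=[\Sym^2\cA]+(n-4)[\cA]+\tfrac{(n-1)(n-4)}{2}
\end{equation}
in the Grothendieck ring of categories. This identity is obtained by
cancellation, so it provides no embedding of one of these categories into another.

For $n=4$, Galkin conjectured that $D^b(F)$ is equivalent to $\Sym^2\cA$. This
was proved for certain cubics by Bottini and Huybrechts (\cite{BH}), and for all
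smooth cubic fourfolds by Kemboi and Segal (\cite{KS}); see also \cite{BLT}. To
our knowledge, whether (\ref{class}) comes from a semiorthogonal decomposition
has remained open for all other $n\geq2$.

The purpose of this paper is to show that it does. We prove
(Theorem \ref{main}) that
$$D^b(F)=\langle E_1,\dots,E_r,\underbrace{\cA,\dots,\cA}_{n-4},\Sym^2\cA\rangle
\qquad\text{for } n\geq5,$$
with $r=(n-1)(n-4)/2$ exceptional objects $E_i$. For surfaces and threefolds the
last two terms of (\ref{class}) are negative, and we prove that
$$\Sym^2\cA=\langle E,\underbrace{\cA,\dots,\cA}_{4-n},D^b(F)\rangle
\qquad\text{for } n=2,3,$$
with one exceptional object $E$.

\bigskip

It is useful to look first at points of $Y$ instead of lines. Let $V$ be a
vector space of dimension $N=n+2$, and let $\cX_1$ be the stack of triples
$(L,\varphi,p)$, where $L$ is a one-dimensional space, $\varphi\in\Hom(L,V)$ and
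$p\in L^{3}$. The open substack $p\neq0$ is $Z=[V/\mu_3]$. Put $\cO(a)=L^{-a}$,
and let $\cW[i,j]$ be the subcategory of the derived category $D(\cX_1)$
generated by $\cO(i),\dots,\cO(j)$. The restriction $\Theta_a$ of $\cO(a)$ to the
divisor $p=0$ fits into a triangle
\begin{equation}\label{theta}
\cO(a+3)\stackrel{p}{\longrightarrow}\cO(a)\longrightarrow\Theta_a,
\end{equation}
and we have
$$\Hom^\bullet(\cO(a),\Theta_b)=\Sym^{b-a}V^*,\qquad
\Hom^\bullet(\cO(a),\cO(b))=\bigoplus_{s\geq0}p^s\Sym^{b-a+3s}V^*.$$
By the first formula, $\Theta_i$ is exceptional and
$\cW[i,j]=\langle\Theta_i,\cW[i+1,j]\rangle$ for $j\geq i+3$. The second space
is unchanged by inverting $p$ if $b-a\leq2$, so restriction identifies
$\cW[j-2,j]$ with $D(Z)$. Thus
\begin{equation}\label{rankone}
\cW[i,j]=\langle\Theta_i,\dots,\Theta_{j-3},D(Z)\rangle\qquad(j\geq i+2).
\end{equation}
Taking $j-i=N-1$ and passing to matrix factorizations, one recovers the
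decomposition of $D^b(Y)$ into $\cA$ and $n-1$ line bundles. This is the approach
of Segal and Shipman (\cite{Se}, \cite{Sh}) to Orlov's theorem \cite{Or}.

\bigskip

For lines, $L$ is replaced by a two-dimensional space. The resulting stack
contains two GIT quotients $X$ and $X'$, whose categories of matrix
factorizations are $D^b(F)$ and $\Sym^2\cA$. This reduction is due to Kemboi and
Segal, who credit its outline to Galkin. For $N=6$ the two quotients differ by a
flop, and \cite{KS} matches tilting objects on the two sides. For $N\neq6$ the
two derived categories are different, and our task is to embed one into the
other and to determine the complement (Theorem \ref{flip}).

We do this by removing one bundle from Kapranov's collection. For $N=6$ it is the
bundle which was found in \cite{KS} to violate the grade restriction rule. The
two main steps describe the category generated by the remaining bundles. We split
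off pieces induced from $\cX_1$ (Proposition \ref{cubes}), and we show that what
is left is defined by a weight condition at a single point
(Proposition \ref{image}).

The complexes we use are those of Weyman (\cite{We}), in the form exploited by
\v Spenko and Van den Bergh (\cite{SVdB}). Decomposing Kapranov's collection by
means of induction functors is an idea found in Toda's work on Grassmannian flips
(\cite{To}). Finally, the case $n=4$ is not reproved here.

\section{Basic setting}

The ground field is $\C$ and all functors are derived. We fix $V$ of dimension
$N\geq4$ and $U$ of dimension $2$, and we set
$$G=GL(U),\qquad R=\Hom(U,V)\oplus\Sym^3U,\qquad\cX=[R/G].$$
Points of $R$ are written $(\varphi,p)$.

An auxiliary torus $\mathbb T=\C^*$ acts on all our stacks by rescaling $p$. It
is needed only in the last section, and we hide it in the notation as follows.
We write $D(\mathcal Z)$ for the bounded derived category of
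$\mathbb T$-equivariant coherent sheaves on $\mathcal Z$, and we omit twists by
characters of $\mathbb T$. The symbol $\Hom^\bullet$ stands for the sum of the
morphism spaces over all shifts and twists, so it is computed by forgetting
$\mathbb T$. An object $E$ is {\it exceptional} if $\Hom^\bullet(E,E)=\C$.
Subcategories are thick and stable under twists. In a semiorthogonal
decomposition there are no morphisms from right to left. An object is {\it built
from} a list of objects if it is an iterated extension of shifts of them, each
member of the list being used once.

The group $G$ has four orbits in $\Sym^3U$. With $u,v$ denoting a basis of $U$,
they give four strata in $\cX$:
$$S_0:\ p=0,\qquad S_1:\ p=u^3,\qquad\Delta:\ p=u^2v,\qquad\Omega:\ p=u^3+v^3.$$
Let $S_2\subset\Delta$ be the locus $\varphi(u)=0$. We consider the open substacks
$$X=\{\varphi\text{ is injective}\},\qquad\cX^\circ=\Delta\cup\Omega,\qquad
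X'=\cX^\circ\setminus S_2.$$
Then $X$ is the total space of $\Sym^3U$ over $\Gr=\Gr(2,V)$, where $U$ now
denotes the tautological bundle. We also have $\Omega=[V^2/H]$, where
$H=\mu_3^2\rtimes\mathfrak S_2$ is the stabilizer of $u^3+v^3$.

Let $\pi:\mathbb P\to\cX$ be the bundle of lines $L\subset U$, and let $M=U/L$.
For $k,l\in\mathbb Z$ we put
$$\cE(k,l)=\pi_*(L^{1-k}M^{-l}).$$
With this shift of indices, the Borel--Weil--Bott theorem is an anticommutation
rule (compare \cite{GS}): $\cE(k,k)=0$ and, for $k>l$,
\begin{equation}\label{bott}
\cE(k,l)=\Sym^{k-l-1}U^*\otimes(\det U^*)^l,\qquad\cE(l,k)\simeq\cE(k,l)[-1].
\end{equation}
For $k>l$, the bundle $\pi^*\cE(k,l)$ is filtered by the line bundles
\begin{equation}\label{filt}
L^{-i}M^{-j},\qquad i+j=k+l-1,\quad l\leq i,j\leq k-1,
\end{equation}
and the counit of adjunction is the projection onto $L^{1-k}M^{-l}$.

\begin{defi}
Let $\cB_m\subset D(\cX)$ be generated by the $\cE(k,l)$ with $0\leq k,l\leq m$.
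Let $\cB'_m$ be generated by the same objects, except $\cE(m,0)$ and $\cE(0,m)$.
\end{defi}

The next statement is well known.

\begin{prop}\label{kapranov}
The restriction functor $\cB_{N-1}\to D(X)$ is an equivalence.
\end{prop}

\begin{proof}
The bundles $\cE(k,l)$, $0\leq l<k\leq N-1$, generate $D^b(\Gr)$ by \cite{Ka}, so
they generate $D(X)$. Let $E,E'$ be two of them. Every irreducible summand of
$E^*\otimes E'\otimes\Sym^\bullet(\Sym^3U^*)$ is a Schur functor of $U^*$ with
highest weight $(\gamma_1,\gamma_2)$, where $\gamma_2\geq2-N$. By Bott's theorem
it has no higher cohomology on $\Gr$. Hence $\Hom^\bullet(E,E')$ is concentrated
in degree $0$ on $X$, as it is on $\cX$. The two spaces agree because
$\cX\setminus X$ has codimension $N-1\geq2$.
\end{proof}

\section{Two induction functors}

Consider the smooth closed substacks
$$\cS=\{p\in L^3\},\qquad\cS'=\{\varphi(L)=0\}$$
of $\mathbb P$. There is a map $\sigma:\cS\to\cX_1$ given by $(L,\varphi|_L,p)$.
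There is also a map $\sigma':\cS'\to\cX_1$ given by $M$, the induced map
$M\to V$, and the image of $p$ in $M^3$.

\begin{defi}
For $k,l\in\mathbb Z$, the functors $\Gamma_l,\Gamma'_k:D(\cX_1)\to D(\cX)$ are
$$\Gamma_l(E)=\pi_*(\sigma^*E\otimes M^{-l}),\qquad
\Gamma'_k(E)=\pi_*(\sigma'^*E\otimes L^{1-k}).$$
\end{defi}

The objects $\Gamma_l(E)$ vanish on $\cX^\circ$, and the objects $\Gamma'_k(E)$
vanish on $X$. Directly from the definition,
\begin{equation}\label{zero}
\Gamma_l(\Theta_{k-1})=\cE(k,l)\otimes\cO_{S_0}.
\end{equation}

\begin{leme}\label{koszul}
Let $k,l\in\mathbb Z$.
\begin{enumerate}
\item $\Gamma_l(\cO(k-1))$ is built from $\cE(k,l)$ and the $\cE(k+i,l+j)$ with
$$(i,j)=(2,1),\ (1,2),\ (0,3),\ (3,3),\ (2,4),\ (1,5),\ (3,6).$$
\item $\Gamma'_k(\cO(l))$ is built from $\cE(k,l)$ and the
$\Lambda^iV^*\otimes\cE(k-i,l)$ with $1\leq i\leq N$.
\end{enumerate}
In both cases, the cone of the natural map from $\cE(k,l)$ is built from the
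other terms.
\end{leme}

\begin{proof}
The substack $\cS$ is the zero locus of a regular section of $\Sym^3U/L^3$, which
is filtered by $L^2M$, $LM^2$, $M^3$. The substack $\cS'$ is the zero locus of a
regular section of $V\otimes L^{-1}$. Tensor the Koszul resolutions by
$L^{1-k}M^{-l}$ and apply $\pi_*$.
\end{proof}

\begin{prop}\label{adj}
Let $k'>l'$ and $E\in D(\cX_1)$. Then
\begin{align*}
\Hom^\bullet(\cE(k',l'),\Gamma_l(E))&=
\begin{cases}0&\text{if }l'>l,\\ \Hom^\bullet(\cO(k'-1),E)&\text{if }l'=l,\end{cases}\\
\Hom^\bullet(\cE(k',l'),\Gamma'_k(E))&=
\begin{cases}0&\text{if }k'<k,\\ \Hom^\bullet(\cO(l'),E)&\text{if }k'=k.\end{cases}
\end{align*}
\end{prop}

\begin{proof}
Fix a splitting $U=L\oplus M$. Let $B\subset G$ be the stabilizer of $L$ and let
$\mathfrak n=\Hom(M,L)$ be the nilradical of its Lie algebra. We have
$\cS=[(\Hom(U,V)\oplus L^3)/B]$. So the cohomology of $\sigma^*\cO(a)\otimes M^j$
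is computed by the invariants of $GL(L)\times GL(M)$ in the complex
$$\C[\Hom(L,V)\oplus L^3]\otimes L^{-a}\otimes
\Sym^\bullet(V^*\otimes M)\otimes\Lambda^\bullet(\mathfrak n^*)\otimes M^j.$$
Both $V^*\otimes M$ and $\mathfrak n^*=L^{-1}M$ contain $M$ with a positive
exponent. Therefore $R\Gamma(\cS,\sigma^*E\otimes M^j)$ is zero for $j>0$, and
$\sigma^*$ identifies it with $R\Gamma(\cX_1,E)$ for $j=0$. This holds for
$E=\cO(a)$, hence for all $E$. Now
$$\Hom^\bullet(\cE(k',l'),\Gamma_l(E))=
\Hom^\bullet_{\cS}(\pi^*\cE(k',l'),\sigma^*E\otimes M^{-l}).$$
In the filtration (\ref{filt}), no factor contributes if $l'>l$, and only the
quotient $L^{1-k'}M^{-l}$ contributes if $l'=l$. This gives the first formula.

Similarly $\cS'=[(\Hom(M,V)\oplus\Sym^3U)/B]$. The coordinates which do not come
from $\cX_1$ have weights $L^{-1}M^{-2}$, $L^{-2}M^{-1}$, $L^{-3}$. Like
$\mathfrak n^*$, they contain $L$ with a negative exponent. So
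$R\Gamma(\cS',\sigma'^*E\otimes L^i)$ is zero for $i<0$ and equals
$R\Gamma(\cX_1,E)$ for $i=0$. The second formula follows from (\ref{filt}).
\end{proof}

\begin{coro}\label{ff}
The functor $\Gamma_l$ is fully faithful on $\cW[i,j]$ if $i\geq l$. The functor
$\Gamma'_k$ is fully faithful on $\cW[i,j]$ if $j<k$.
\end{coro}

\begin{proof}
Let $k>l$ and consider the maps
$$\Hom^\bullet(\cO(k-1),E)\to\Hom^\bullet(\Gamma_l\cO(k-1),\Gamma_lE)\to
\Hom^\bullet(\cE(k,l),\Gamma_lE).$$
Their composition is the isomorphism constructed in Proposition \ref{adj}. The
cone of $\cE(k,l)\to\Gamma_l\cO(k-1)$ is built from objects $\cE(k',l')$ with
both indices greater than $l$. By (\ref{bott}) and Proposition \ref{adj}, the
second map is an isomorphism, and hence so is the first. For $\Gamma'_k$ use the
map $\cE(k,l)\to\Gamma'_k\cO(l)$, whose cone is built from objects with both
indices less than $k$.
\end{proof}

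\section{Removing the cubes}

In this section and the next one we fix $m\geq5$. For $0\leq l\leq m-6$ we put
$$\cK_l=\Gamma_l(\cW[l,m-4]).$$
By Corollary \ref{ff} and (\ref{rankone}), $\cK_l$ decomposes into $m-6-l$
exceptional objects and one copy of $D(Z)$. Let $\cR_m\subset D(\cX^\circ)$ be
the subcategory generated by the restrictions of the objects of $\cB'_m$.

\begin{prop}\label{cubes}
There is a semiorthogonal decomposition
$$\cB'_m=\langle\cK_0,\dots,\cK_{m-6},\cQ\rangle$$
such that restriction to $\cX^\circ$ is an equivalence $\cQ\to\cR_m$. In
particular $\cB'_5\simeq\cR_5$.
\end{prop}

\begin{proof}
The category $\cK_l$ is generated by the $\Gamma_l\cO(k-1)$ with $l<k\leq m-3$.
For these, all indices in Lemma \ref{koszul}(1) lie in $[l,m]$, and the index $0$
can occur only in the term $\cE(k,l)$, where $k\neq m$. Hence
$\cK_l\subset\cB'_m$. Proposition \ref{adj} then gives
$\Hom^\bullet(\cK_{l'},\cK_l)=0$ for $l'>l$.

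Each component of $\cK_l$ is generated by an object $T$ such that
$\Lambda=\Hom^\bullet(T,T)$ is $\C$ or $\C[V]\rtimes\mu_3$, placed in degree $0$.
For $E\in D(\cX)$, the space $\Hom^\bullet(E,T)$ is a finitely generated module
over $\C[R]^G$, and this ring acts through $\Lambda$. Since $\Lambda$ is
noetherian of finite global dimension, $R\Hom(E,T)$ is a perfect
$\Lambda$-module. So the inclusion of each component has a left adjoint. We
obtain the decomposition, with $\cQ$ the left orthogonal of the $\cK_l$ in
$\cB'_m$.

The objects of $\cQ$ satisfy more vanishing conditions than those which define
them.

\begin{leme}\label{more}
Let $E\in\cQ$. Then
\begin{enumerate}
\item $\Hom^\bullet(E,\cE(k,l)\otimes\cO_{S_0})=0$ for all $k,l\leq m-6$;
\item $\Hom^\bullet(E,\Gamma_l\cO(a))=0$ for all $l\leq m-6$ and $a\leq m-4$.
\end{enumerate}
\end{leme}

\begin{proof}
If $l<0$, then $E$ is left orthogonal to the whole image of $\Gamma_l$, by
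Proposition \ref{adj}. In (1) we may assume $l<k$ by (\ref{bott}), and then
$l\geq0$ by (\ref{zero}). In that case
$\Theta_{k-1}\in\cW[k-1,k+2]\subset\cW[l,m-4]$, so
$\cE(k,l)\otimes\cO_{S_0}$ belongs to $\cK_l$. This proves (1).

In (2) we may also assume $l\geq0$. For $m-6\leq a\leq m-4$ the object
$\Gamma_l\cO(a)$ belongs to $\cK_l$. For $a\leq m-7$ we apply $\Gamma_l$ to the
triangle (\ref{theta}). Its third term becomes $\cE(a+1,l)\otimes\cO_{S_0}$,
which is covered by (1), and we conclude by descending induction on $a$.
\end{proof}

Let $E\in\cQ$ and $E'=\cE(k',l')$ with $0\leq l'<k'\leq m$. We claim that
$\Hom^\bullet(E,E')$ does not change when we remove $S_0$ and then $S_1$. Recall
that the local cohomology of $E'$ along a smooth closed substack $S$, with normal
bundle $\cN$, is concentrated in one degree and has an exhaustive increasing
filtration with factors
$$E'|_S\otimes\det\cN\otimes\Sym^s\cN,\qquad s\geq0.$$
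As $E$ is perfect, it is enough to show that $\Hom^\bullet(E,-)$ kills these
factors.

For $S_0$ we have $\cN=\Sym^3U$ and $\det\cN=(\det U)^6$. By (\ref{filt}), all
weights $L^{-i}M^{-j}$ of the factors satisfy $i,j\leq m-7$. So the factors are
sums of sheaves $\cE(k,l)\otimes\cO_{S_0}$ with $l<k\leq m-6$, and
Lemma \ref{more}(1) applies.

The map $\pi$ identifies the open part $p\neq0$ of $\cS$ with the closed substack
$S_1$ of $\cX\setminus S_0$. Here $\cN=\Sym^3U/L^2U$ is filtered by $LM^2$ and
$M^3$, so $\det\cN=LM^5$. The factors are therefore filtered by line bundles
$L^{-a}M^{-l}$ on $S_1$ with $l\leq m-6$. Restricting from $\cS$ to $S_1$ amounts
to inverting $p$, whence
$$\Hom^\bullet_{S_1}(E|_{S_1},L^{-a}M^{-l})=
\varinjlim_s\Hom^\bullet(E,\Gamma_l\cO(a-3s)).$$
This is zero by Lemma \ref{more}(2), and the claim is proved.

Thus $\cQ\to D(\cX^\circ)$ is fully faithful. Its image is thick because $\cQ$ is
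idempotent complete. Since the $\cK_l$ vanish on $\cX^\circ$, the image is
$\cR_m$.
\end{proof}

\section{Weights along the discriminant}

The stabilizer of $u^2v$ in $G$ is $\C^*$, acting by $u\mapsto s^{-1}u$,
$v\mapsto s^2v$. Hence $\Delta=[V^2/\C^*]$. On $\Delta$ the line $L=\C u$ is
determined by $p$, and $L^{-a}M^{-b}$ is the line bundle $\cO_\Delta(a-2b)$
attached to the character $s^{a-2b}$. Let $P_j$ be the restriction of
$\cO_\Delta(j)$ to $S_2$. We regard both $\cO_\Delta(j)$ and $P_j$ as sheaves on
$\cX^\circ$.

By the {\it weights} of $E\in D(\cX^\circ)$ we mean the weights of $\C^*$ on its
derived fibre at the point $(0,u^2v)$. Let $\cJ[c,d]$ be the subcategory of
objects with all weights in $[c,d]$.

The divisor $\Delta\subset\cX^\circ$ is cut out by the discriminant, a section of
$(\det U)^6$, which has weight $6$. The substack $S_2\subset\Delta$ is cut out by
a regular section of $V\otimes L^{-1}$, which has weight $1$. Consequently
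\begin{equation}\label{P}
P_j\text{ is built from the }\Lambda^iV^*\otimes\cO_\Delta(j-i),\quad0\leq i\leq N,
\end{equation}
the determinant of the normal bundle of $S_2$ in $\cX^\circ$ has weight $N+6$,
and $P_j\in\cJ[j-N-6,j]$.

The following is a special case of the window theorem of Halpern-Leistner and of
Ballard, Favero and Katzarkov (\cite{HL}, \cite{BFK2}).

\begin{prop}\label{window}
The $P_j$ are exceptional, and restriction $\cJ[d-N-5,d]\to D(X')$ is an
equivalence for every $d$. For $c\leq d-N-5$ we have
\begin{align}
\cJ[c,d]&=\langle\cJ[d-N-5,d],P_d,P_{d-1},\dots,P_{c+N+6}\rangle,\label{J}\\
D(\cX^\circ)&=\langle\dots,P_{d+2},P_{d+1},\cJ[c,d],P_{c+N+5},P_{c+N+4},\dots\rangle.
\label{all}
\end{align}
\end{prop}

\begin{proof}
The fixed points of $\C^*$ over $\cX^\circ$ are the $(0,\alpha u^2v)$,
$\alpha\neq0$, and they form one orbit of the diagonal torus. The points which
tend to them as $s\to\infty$ are those with $\varphi(u)=0$ and
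$p=\alpha u^2v+\beta u^3$. Since $p$ determines $\C u$, the closed substack $S_2$
is the quotient of this set by $B$. It is thus a Kempf--Ness stratum. By
\cite[Theorem 2.10 and Amplification 2.11]{HL}, the objects with weights in a
given set of $N+6$ consecutive integers form a category equivalent to $D(X')$,
the $P_j$ are exceptional, and (\ref{all}) holds for $c=d-N-5$.

To fix the order of the terms and to treat the other values of $c$, note that
the coordinate $\varphi(v)$ on $S_2=[V/\C^*]$ is a section of $V\otimes\cO(-2)$.
So $\Hom^\bullet_{S_2}(\cO(i),\cO(j))=0$ for $i<j$. The minimal free resolution
of $E|_{S_2}$ involves only those $\cO(i)$ for which $i$ is a weight of $E$. By
adjunction and Grothendieck duality we get, for $E\in\cJ[c,d]$,
$$\Hom^\bullet(E,P_j)=0\ \text{ if }j>d,\qquad
\Hom^\bullet(P_j,E)=0\ \text{ if }j<c+N+6.$$
Hence $\cJ[c,d]$ is contained in the right hand side of (\ref{J}). The opposite
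inclusion is clear, and (\ref{all}) follows.
\end{proof}

\begin{prop}\label{image}
If $N\leq3m-10$, then $\cR_m=\cJ[3-2m,\,m-2]$.
\end{prop}

\begin{proof}
Put $c=3-2m$ and $d=m-2$, so that $c\leq d-N-5$. By (\ref{filt}), for $k>l$ the
weights of $\cE(k,l)$ lie between $l-2k+2$ and $k-1-2l$. If $0\leq l<k\leq m$ and
$(k,l)\neq(m,0)$, they belong to $[c,d]$. So $\cR_m\subset\cJ[c,d]$.

Consider the smooth substack $\{p\in L^2U\}$ of $\mathbb P$. It is the zero locus
of a regular section of $\Sym^3U/L^2U$, and over $\cX^\circ$ it maps
isomorphically onto $\Delta$. Its Koszul resolution shows that, on $\cX^\circ$,
the sheaf $\cO_\Delta(k-1-2l)$ is built from
\begin{equation}\label{four}
\cE(k,l),\quad\cE(k+1,l+2),\quad\cE(k,l+3),\quad\cE(k+1,l+5).
\end{equation}
For $0\leq k\leq m-1$ and $0\leq l\leq m-5$, all these indices lie in $[0,m]$,
and neither $(m,0)$ nor $(0,m)$ occurs. In this range $k-1-2l$ takes every value
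from $9-2m$ to $m-2$. Therefore
\begin{equation}\label{inside}
\cO_\Delta(j)\in\cR_m\qquad\text{for }c+6\leq j\leq d.
\end{equation}
By (\ref{P}), it follows that $P_j\in\cR_m$ for $c+N+6\leq j\leq d$.

Next we show that $\cR_m$ and all the $P_j$, $j\in\mathbb Z$, together generate
$D(\cX^\circ)$. In (\ref{inside}) there are $3m-10\geq N$ consecutive values of
$j$. Using (\ref{P}) repeatedly, we obtain $\cO_\Delta(j)$ for every $j$, hence
every object supported on $\Delta$. It remains to see that $\cR_m$ generates the
quotient category $D(\Omega)$. For this it suffices that every irreducible
representation of $H$ occur in one of the bundles which generate $\cB'_5$. There
are nine such representations:
$$(\det U^*)^i\quad(0\leq i\leq5),\qquad U^*\otimes(\det U^*)^i\quad(0\leq i\leq2).$$
Apart from $(\det U^*)^5$, they are given by the bundles $\cE(i+1,i)$ and
$\cE(i+2,i)$ of $\cB'_5$. The group $H$ acts on $u^*v^*\in\Sym^2U^*$ by
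$(\det U^*)^4$, so $(\det U^*)^5$ occurs in $\cE(4,1)$.

Finally, consider the projection functor onto the component $\cJ[c,d]$ of
(\ref{all}). It fixes $\cR_m$, which contains the $P_j$ with $c+N+6\leq j\leq d$,
and it kills all other $P_j$. So it sends a set of generators of $D(\cX^\circ)$
into $\cR_m$. Hence $\cJ[c,d]\subset\cR_m$.
\end{proof}

\section{Comparison of the two quotients}

We first account for the bundle which was omitted from $\cB'_m$. We identify
$\cB_{N-1}$ with $D(X)$ by Proposition \ref{kapranov}.

\begin{leme}\label{extra}
Let $N\geq7$, and let $E_0$ be the line bundle $\det U$ on the zero section
$\Gr\subset X$. Then $E_0$ is exceptional and $D(X)=\langle E_0,\cB'_{N-1}\rangle$.
\end{leme}

\begin{proof}
Put $m=N-1\geq6$. For $0\leq l<k\leq m$, the space $\Hom^\bullet(\cE(k,l),E_0)$
is the cohomology on $\Gr$ of the Schur functor of $U^*$ with highest weight
$(-l-1,-k)$. By Bott's theorem it vanishes if the sequence
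$$(N-2-l,\ N-2-k,\ N-3,\dots,1,0)$$
has a repetition. This happens unless $(k,l)=(m,0)$. So
$\Hom^\bullet(\cB'_m,E_0)=0$.

The Koszul resolution $\det U\otimes\Lambda^\bullet(\Sym^3U^*)$ of $E_0$ reads
$$\cE(6,5)\to\cE(6,2)\to\cE(5,0)\oplus\cE(3,2)\to\cE(3,-1)\to\cE(0,-1).$$
Its first three terms are in $\cB'_m$. Since $\Gamma'_m\cO(3)$ vanishes on $X$,
Lemma \ref{koszul}(2) shows that $\cE(-1,3)$, and hence $\cE(3,-1)$, lies in
$\cB'_m\subset D(X)$. Thus the cone of $\cE(0,-1)\to E_0$ is in $\cB'_m$, and
$$\Hom^\bullet(E_0,E_0)=\Hom^\bullet(\det U,E_0)=H^\bullet(\Gr,\cO)=\C.$$
Moreover, the subcategory generated by $E_0$ and $\cB'_m$ contains $\cE(-1,0)$.
Since $\Gamma'_m\cO(0)$ vanishes on $X$, it also contains $\cE(m,0)$, so it is
all of $D(X)$.
\end{proof}

\begin{theo}\label{flip}
\begin{enumerate}
\item If $N\geq7$, then $D(X)$ has a semiorthogonal decomposition whose
components are $D(X')$, $N-6$ copies of $D(Z)$, and $(N-3)(N-6)/2$ exceptional
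objects.
\item If $N=4$ or $5$, then $D(X')$ has a semiorthogonal decomposition whose
components are $D(X)$, $6-N$ copies of $D(Z)$, and one exceptional object.
\end{enumerate}
\end{theo}

\begin{proof}
Assume first that $N\geq7$, and take $m=N-1$. Then $N\leq3m-10$. By
Lemma \ref{extra} and Propositions \ref{cubes} and \ref{image},
$$D(X)=\langle E_0,\cK_0,\dots,\cK_{N-7},\cQ\rangle,\qquad
\cQ\simeq\cJ[5-2N,\,N-3].$$
The $\cK_l$ contribute $N-6$ copies of $D(Z)$ and $\binom{N-6}{2}$ exceptional
objects. By (\ref{J}), $\cQ$ decomposes into $D(X')$ and $2N-13$ exceptional
objects. This proves (1), because
$$1+\binom{N-6}{2}+(2N-13)=\frac{(N-3)(N-6)}{2}.$$

For $N\leq5$ we take $m=5$. By Propositions \ref{cubes} and \ref{image},
restriction gives an equivalence $\cB'_5\simeq\cJ[-7,3]$.

Let $N=5$. Then $\cB'_5\simeq D(X')$ by Proposition \ref{window}. For
$1\leq l\leq4$, the cone of $\cE(5,l)\to\Gamma'_5\cO(l)$ lies in $\cB_4$, by
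Lemma \ref{koszul}(2). Together with Proposition \ref{adj}, this gives
$$\cB'_5=\langle\Gamma'_5\cW[1,4],\ \cB_4\rangle.$$
We conclude by Corollary \ref{ff}, (\ref{rankone}) and Proposition \ref{kapranov}.

Let $N=4$. Let $\cB''\subset\cB'_5$ be generated by $\cB_4$ and the $\cE(5,l)$,
$2\leq l\leq4$; that is, we also omit $\cE(5,1)$. The weights of these bundles
lie in $[-6,3]$, so $\cB''\to D(X')$ is fully faithful by
Proposition \ref{window}. By (\ref{P}) and (\ref{four}), $P_3$ is built from the
tensor products of $\Lambda^iV^*$, $0\leq i\leq4$, with
$$\cE(4-i,0),\quad\cE(5-i,2),\quad\cE(4-i,3),\quad\cE(5-i,5).$$
All these terms are in $\cB''$, except for a single copy of $\cE(1,5)$. As $P_3$
vanishes on $X'$, the image of $\cB''$ in $D(X')$ contains $\cE(5,1)$. It
therefore contains the image of $\cB'_5$, which is $D(X')$. So
$\cB''\simeq D(X')$. Applying Lemma \ref{koszul}(2) and Proposition \ref{adj}
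twice, we get
$$\cB''=\langle\Gamma'_5\cW[2,4],\ \cB_4\rangle=
\langle\Gamma'_5\cW[2,4],\ \Gamma'_4\cW[0,3],\ \cB_3\rangle,$$
and we conclude as for $N=5$.
\end{proof}

\section{Back to the cubic}

Let $f\in\Sym^3V^*$ define a smooth cubic $Y\subset\mathbb P(V)$ of dimension
$n=N-2\geq2$. Following \cite{GK}, $\Sym^2\cA$ denotes the category of
$\mathfrak S_2$-equivariant objects in the idempotent complete dg category
$\cA\otimes\cA$. It is an admissible subcategory of
$D^b_{\mathfrak S_2}(Y\times Y)$.

The formula $W(\varphi,p)=\langle f,\Sym^3\varphi(p)\rangle$ defines a function
on $\cX$ and a function on $\cX_1$, both linear in $p$. Letting $t$ act by $W$,
we view our categories as dg categories linear over the graded ring $\C[t]$, that
is, over the category of perfect complexes on $[\mathbb A^1/\mathbb T]$. The
latter is generated by the twists of $\cO$, so all our subcategories are linear.
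The restriction functors are linear. So are $\Gamma_l$ and $\Gamma'_k$, because
the two functions $W$ have the same pullback to $\cS$ and to $\cS'$. Hence all
the identifications in Theorem \ref{flip} are linear.

We recall how one passes to matrix factorizations (see \cite{Pr}, \cite{HLP}).
For a linear category $\mathcal C$, consider the category of modules in
$\mathcal C$ over the $\C[t]$-algebra $\C=\C[t]/(t)$. Divide it by the
subcategory generated by the free modules $E\otimes_{\C[t]}\C$, and let
$\MF(\mathcal C)$ be the idempotent completion of the quotient. If
$\mathcal C=D(\mathcal Z)$ for one of our smooth stacks, the modules are the
bounded coherent complexes on the derived zero fibre of $W$, and the free modules
generate the perfect complexes. Thus $\MF(D(\mathcal Z))$ is the idempotent
completion of the $\mathbb T$-equivariant singularity category of $W^{-1}(0)$.

\begin{leme}\label{transfer}
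If $\mathcal C=\langle\mathcal C_1,\dots,\mathcal C_s\rangle$ is a linear
semiorthogonal decomposition, then
$\MF(\mathcal C)=\langle\MF(\mathcal C_1),\dots,\MF(\mathcal C_s)\rangle$.
\end{leme}

\begin{proof}
We may assume $s=2$. The inclusion $i_1$ has a left adjoint $q_1$, and the
inclusion $i_2$ has a right adjoint $q_2$. These adjoints are linear, since
perfect complexes are dualizable. The decomposition is expressed by the two
adjunctions, the relations $q_1i_1\simeq\operatorname{id}$,
$q_2i_2\simeq\operatorname{id}$, $q_1i_2=0$, and the triangle
$i_2q_2\to\operatorname{id}\to i_1q_1$. Linear functors and their morphisms act
on modules, and linear functors preserve free modules. So all these data pass to
$\MF$.
\end{proof}

The next proposition is assembled from known results, as in
\cite[Sections 2 and 3.5]{KS} for $N=6$.

\begin{prop}\label{values}
One has
$$\MF(D(Z))\simeq\cA,\qquad\MF(D(X))\simeq D^b(F),\qquad
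\MF(D(X'))\simeq\Sym^2\cA.$$
If $\mathcal C$ is generated by an exceptional object, then
$\MF(\mathcal C)\simeq D^b(\operatorname{Spec}\C)$.
\end{prop}

\begin{proof}
We have $[Z/\mathbb T]=[V/\C^*]$, with $W=f$. Since $N>3$, Orlov's theorem
\cite{Or} identifies the graded singularity category of $\C[V]/(f)$ with $\cA$.

The theorem of Isik and Shipman (\cite{Is}, \cite{Sh}) concerns a regular section
of a vector bundle on a smooth variety. It identifies the derived category of the
zero locus with the $\C^*$-equivariant singularity category of the hypersurface
which the section defines in the dual bundle. The variety $F$ is smooth of
dimension $2n-4$ (\cite{AK}), so the section of $\Sym^3U^*$ on $\Gr$ given by $f$
is regular. This yields the second equivalence.

On $\Delta$ we have $W=\frac13\,df_{\varphi(u)}(\varphi(v))$. As $Y$ is smooth,
the derivative of $W$ with respect to $\varphi(v)$ is nonzero whenever
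$\varphi(u)\neq0$. So the zero fibre of $W$ in $X'$ is smooth along $\Delta$.
The complexes supported there are perfect, and therefore
$\MF(D(X'))\simeq\MF(D(\Omega))$. Now $[\Omega/\mathbb T]$ is the quotient of
$V^2$ by the group
$$\{(s_1,s_2)\in(\C^*)^2\mid s_1^3=s_2^3\}\rtimes\mathfrak S_2,$$
and $W(x,y)=f(x)+f(y)$. By the graded Thom--Sebastiani theorem
(\cite[Section 5]{BFK1}), the exterior tensor product identifies $\cA\otimes\cA$
with the idempotent completion of the category of factorizations of $f(x)+f(y)$
equivariant under the first factor of this group. This identification commutes
with the exchange of $x$ and $y$. Taking $\mathfrak S_2$-equivariant objects
gives the third equivalence.

In the last case, $\mathcal C$ is the category $D(\operatorname{Spec}\C)$ with
$W=0$. Its singularity category is generated by the twists of $\C$. The
endomorphisms of $\C$, summed over shifts and twists, form the ring
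$\C[\theta^{\pm1}]$, where $\theta$ identifies the shift $[2]$ with the twist by
a generating character of $\mathbb T$. So $\MF(\mathcal C)$ is generated by one
object whose derived endomorphism algebra is $\C$.
\end{proof}

\begin{theo}\label{main}
Let $Y$ be a smooth complex cubic hypersurface of dimension $n$, with Kuznetsov
component $\cA$ and Fano variety of lines $F$.
\begin{enumerate}
\item If $n\geq5$, there is a semiorthogonal decomposition
$$D^b(F)=\langle E_1,\dots,E_r,\underbrace{\cA,\dots,\cA}_{n-4},\Sym^2\cA\rangle,$$
where $r=(n-1)(n-4)/2$ and the $E_i$ are exceptional objects.
\item If $n=2$ or $3$, there is a semiorthogonal decomposition
$$\Sym^2\cA=\langle E,\underbrace{\cA,\dots,\cA}_{4-n},D^b(F)\rangle,$$
where $E$ is an exceptional object.
\end{enumerate}
\end{theo}

\begin{proof}
Apply Lemma \ref{transfer} and Proposition \ref{values} to Theorem \ref{flip},
with $N=n+2$. We obtain decompositions with the stated components, in some order.
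Both $D^b(F)$ and $\Sym^2\cA$ are smooth and proper, so all components are
admissible and can be reordered by mutations.
\end{proof}

Together with the equivalence $D^b(F)\simeq\Sym^2\cA$ proved in \cite{KS} for
$n=4$, this gives the following.

\begin{coro}
For every smooth complex cubic hypersurface of dimension $n\geq2$, the identity
(\ref{class}) is induced by a semiorthogonal decomposition. The category
$\Sym^2\cA$ is an admissible subcategory of $D^b(F)$ if $n\geq4$, and $D^b(F)$ is
an admissible subcategory of $\Sym^2\cA$ if $n\leq4$.
\end{coro}

\end{document}
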